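\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{defin}{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\TV}{TV}

\title{Global entropy solutions with large data\\ for generic one-dimensional elastic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

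\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a uniformly convex function on $\RR^m$ whose derivatives of order two and higher are bounded. We study the periodic Cauchy problem for the $2m$ conservation laws $v_t=u_x$, $u_t=\nabla W(v)_x$. For every $m$ and generic $W$, we prove that an open and dense set of absolutely continuous data gives rise to entropy solutions defined for all time. Neither the amplitude nor the total variation of the data is restricted. Moreover, every datum of finite energy has a global weak solution that satisfies the entropy inequality up to an arbitrarily small jump of the energy at $t=0$. The hypotheses on $W$ are explicit conditions on the eigenvalues and eigenvectors of its Hessian. No Riemann invariants and no additional entropies are needed. The solutions are obtained by convex integration. They have finite energy, and are not claimed to be unique or of bounded variation. We end with explicit examples whose eigenframes are not rich.
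\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the existence, for all time and for large data, of solutions to
\begin{equation}\label{claw}
v_t-u_x=0,\qquad u_t-\nabla W(v)_x=0,
\end{equation}
where $v$ and $u$ take values in $\RR^m$ and $W$ is convex. This is the equation $y_{tt}=\nabla W(y_x)_x$ of plane elastic waves, written as a system of $2m$ conservation laws. We show that, for generic $W$, generic periodic data of arbitrarily large total variation have global entropy solutions. To our knowledge, for $m\geq2$ and $W$ without special structure, large data were previously known to have global solutions only in a measure-valued sense (see e.g.\ \cite{dst}).

The theorems of Glimm \cite{glimm} and of Bianchini and Bressan \cite{bb} solve general strictly hyperbolic systems when the variation of the data is small. Removing this restriction is the problem that motivates the study of fluxes with prescribed eigenvectors by Benfield, Jenssen and Kogan \cite{bjk}. The classical results for large data rest on special structure: the geometry of the wave curves, as in Nishida's theorem \cite{nishida}, or the large family of entropies required by compensated compactness. The latter method applies to \eqref{claw} when $m=1$, under conditions on the inflection points of the stress \cite{diperna,lin}. See \cite{daf} for an account of both methods. A typical system of more than two equations has no such structure, and for some systems the variation of a solution blows up in finite time \cite{jenssen}.

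We use convex integration instead. In several space dimensions this method gives weak solutions of the Euler equations for all data, with an initial jump of the energy \cite{wied}, and admissible solutions for a set of data that is dense in the energy space \cite{sw,cvy1}. In one dimension it has been used to prove non-uniqueness. Kirchheim, M\"uller and \v Sver\'ak \cite{kms} wrote the case $m=1$ of \eqref{claw}, together with the energy equation, as a differential inclusion. Chen, Vasseur and Yu \cite{cvy2} treated certain $2\times2$ systems without an entropy inequality, and Krupa \cite{krupa} obtained non-unique entropy solutions for a special stress. The closest work is that of Lorent and Peng \cite{lp}, who proved for $m=1$ that the local rank-one convex hull has interior points. Our Lemma~\ref{lem-local} is the version of their construction for arbitrary $m$.

The open set found in this way is very thin, and it is available only near non-degenerate states. Three further steps lead to a global existence theorem. First, by means of the parabolic equation $H_a=\sqrt{\Delta H}$ in state space, we show that the hull contains a tube of uniform width around the whole constitutive set of a nearby elastic system. Second, we show that all data have global approximate solutions that never leave this tube. They come from a viscous stress that is bounded, as in \cite{kr}, and that acts in both $t$ and $x$. Third, the energy needed to enter the tube is collected from finitely many weak shocks.

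Section~\ref{sect-problem} formulates the problem and the results. Section~\ref{sect-geom} reduces the problem to finding subsolutions. The three steps above occupy Sections~\ref{sect-hull}, \ref{sect-sub} and~\ref{sect-data}. Section~\ref{sect-ex} shows that our hypotheses are generic and gives examples.

\section{Problem formulation}\label{sect-problem}

Let $\cW$ be the set of smooth functions $W\colon\RR^m\to\RR$ such that $D^2W\geq c_0^2I$ for some $c_0>0$, and $D^kW$ is bounded for each $k\geq2$. With the seminorms $|W(0)|$, $|\nabla W(0)|$ and $\sup|D^kW|$, $k\geq 2$, it is an open subset of a Fr\'echet space, hence a Baire space. We write
\[
\TT=\RR/\mathbb Z,\qquad \Pi=[0,\infty)\times\TT,\qquad U=(v,u),\qquad \eta(U)=\tfrac12|u|^2+W(v).
\]

\begin{problem}\label{pr}
Given $U_0\in L^2(\TT)$, find $U\in L^\infty((0,\infty);L^2(\TT))$ that solves \eqref{claw} with datum $U_0$ in the sense of distributions and satisfies
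\begin{equation}\label{entropy}
\iint_\Pi\big(\eta(U)\chi_t-u\cdot\nabla W(v)\,\chi_x\big)+\int_\TT\big(\eta(U_0)+\eps\big)\chi(0,\cdot)\geq0
\qquad\text{for all }0\leq\chi\in C_c^\infty(\Pi)
\end{equation}
with $\eps=0$. Such a function is called a \emph{global entropy solution}.
\end{problem}

Let $c_1^2\leq\dots\leq c_m^2$, with $c_i>0$, be the eigenvalues of $D^2W$, and let $r_1,\dots,r_m$ be orthonormal eigenvectors. The Jacobian of the flux in \eqref{claw} has eigenvalues $\pm c_i$ and eigenvectors $(r_i,\mp c_ir_i)$. Where the $c_i$ are distinct we put
\[
N_i=\tfrac12\nabla(c_i^2)=\tfrac12D^3W(r_i,r_i,\cdot).
\]
If the $N_i$ are linearly independent, we define a vector $\omega$ by $\omega\cdot N_i=c_i^2$, $i=1,\dots,m$, and set
\begin{equation}\label{kappa}
\kappa_i=5D^3W(r_i,r_i,r_i)-6D^3W(r_i,\nabla_{r_i}r_i,\omega)-2D^4W(r_i,r_i,r_i,\omega).
\end{equation}

\begin{defin}
Let $\gamma>0$. A point of $\RR^m$ is \emph{$\gamma$-non-degenerate} if the numbers $c_{i+1}-c_i$, $|\det(N_1,\dots,N_m)|$ and $|\kappa_1|$ are all at least $\gamma$ at this point. We write $W\in\cW_*$ if $W\in\cW$ and, for some $\gamma$, every ball of radius $1/\gamma$ contains a $\gamma$-non-degenerate point.
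\end{defin}

Below, $AC$ stands for absolutely continuous functions, normed by the sum of the supremum and the total variation.

\begin{theorem}[Generic data]\label{thm-main}
Let $W\in\cW_*$. Let $\Omega\subset\RR^m$ be an open set on which the $c_i$ are distinct, and in which the points where $r_i\cdot\nabla c_i\neq0$ for at least one $i$ are dense. Then every datum in an open and dense subset of $AC(\TT;\Omega\times\RR^m)$ has a global entropy solution.
\end{theorem}

\begin{theorem}[Arbitrary data]\label{thm-all}
Let $W\in\cW_*$. For every $U_0\in L^2(\TT)$ and every $\eps>0$, there is a weak solution $U\in L^\infty((0,\infty);L^2(\TT))$ of \eqref{claw} with datum $U_0$ that satisfies \eqref{entropy}.
\end{theorem}

\begin{theorem}[Generic energies]\label{thm-generic}
The set $\cW_*$ is open and dense in $\cW$. For every $W$ in a residual subset of $\cW$, every datum in an open and dense subset of $AC(\TT;\RR^{2m})$ has a global entropy solution.
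\end{theorem}

The following comments describe the scope of these statements.
\begin{enumerate}
\item (\emph{Non-degeneracy}) For $m=1$ we have $W'''\kappa_1=\pm(5W'''^2-4W''W'''')$, which is the quantity found in \cite{lp}. Membership in $\cW_*$ places no restriction on $W$ in any given bounded set. In particular, Theorem~\ref{thm-all} allows eigenvalues to cross.
\item (\emph{Behavior at infinity}) The assumptions on $W$ for large $|v|$ are used in the proofs. They exclude singular energies, such as that of a polytropic gas.
\item (\emph{Initial energy}) The solutions in Theorem~\ref{thm-all} satisfy the exact local entropy inequality for $t>0$. We do not know whether one can take $\eps=0$ for every datum.
\item (\emph{Regularity}) We do not show that the solutions are bounded, of bounded variation, unique, or limits of vanishing viscosity approximations. The only entropy considered is $\eta$.
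\end{enumerate}
Until Section~\ref{sect-ex}, a function $W\in\cW_*$ and its constants $c_0,\gamma$ are fixed.

\section{Geometric preliminaries}\label{sect-geom}

The material of this section is an adaptation of standard arguments \cite{ms,kms,dls}. We give the proof because our fields are unbounded and only continuous almost everywhere.

\subsection{Constitutive set, laminates, reducible sets}

Let $\LL=\RR^{3m+2}$, with points $A=(v,u,\sigma,E,q)$, where $E,q\in\RR$. The \emph{constitutive set} $K$ is the zero set of
\[
d(A)=|\sigma-\nabla W(v)|+|E-\eta(U)|+|q+u\cdot\nabla W(v)|.
\]
A \emph{perturbation} on a square $S$ in the $(t,x)$-plane is a field $Y=(\Phi_{xx},\Phi_{xt},\Phi_{tt},\psi_x,-\psi_t)$, where $\Phi\colon S\to\RR^m$ and $\psi\colon S\to\RR$ are smooth and vanish near $\del S$. It has mean zero and solves
\begin{equation}\label{linear}
v_t-u_x=0,\qquad u_t-\sigma_x=0,\qquad E_t+q_x=0.
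\end{equation}
The wave cone of \eqref{linear} is
\[
\Lambda=\{(n_1^2\xi,\,n_0n_1\xi,\,n_0^2\xi,\,n_1\zeta,\,-n_0\zeta):\ \xi\in\RR^m,\ n_0,n_1,\zeta\in\RR\}.
\]
It contains $(0,0,0,0,1)$ and all vectors $(\xi,-s\xi,s^2\xi,\zeta,s\zeta)$, and it spans $\LL$. A set or a function is \emph{$\Lambda$-convex} if it is convex along lines with direction in $\Lambda$. A \emph{laminate} is a probability measure obtained from a Dirac mass by finitely many splittings. Each splitting replaces an atom by two atoms with the same total mass and barycenter, whose positions differ by an element of $\Lambda$.

\begin{defin}
An open $\Lambda$-convex set $\cV\subset\{E>\eta(U)\}$ is \emph{reducible} if each of its points is the barycenter of laminates $\nu$, supported in $\cV$, for which the mean value $\av{\nu,d}$ is arbitrarily small.
\end{defin}

\subsection{From subsolutions to solutions}

\begin{defin}\label{def-sub}
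Let $\cV$ be reducible, $U_0\in L^2(\TT)$ and $E_0\in L^1(\TT)$. A field $A\in L^1_{\rm loc}(\Pi;\LL)$ is a \emph{subsolution} with data $(U_0,E_0)$ if:
\begin{enumerate}
\item[1)] the first two equations in \eqref{linear} hold in the sense of distributions, with datum $U_0$;
\item[2)] $\iint(E\chi_t+q\chi_x)+\int E_0\,\chi(0,\cdot)\geq0$ for all $0\leq\chi\in C_c^\infty(\Pi)$;
\item[3)] for almost every $z\in\Pi$, either $A(z)\in K$, or $A(z)\in\cV$ and $A$ is continuous at $z$.
\end{enumerate}
\end{defin}

\begin{proposition}\label{prop-ci}
If there is a subsolution with data $(U_0,E_0)$, then \eqref{claw} has a weak solution in $L^\infty((0,\infty);L^2(\TT))$ with datum $U_0$ that satisfies \eqref{entropy} with $E_0$ in place of $\eta(U_0)+\eps$.
\end{proposition}

\begin{proof}
1) Let $A_0\in\cV$ and $\eps>0$. There is a perturbation $Y$ on the unit square such that $A_0+Y$ takes values in $\cV$ and $\int d(A_0+Y)<\eps$. To see this, take a laminate in $\cV$ with barycenter $A_0$ and $\av{\nu,d}<\eps$. All its splitting segments lie in $\cV$. Let the first one have endpoints $A_0+\tau_\pm Z$, where $Z\in\Lambda$ has parameters $n_0,n_1,\xi,\zeta$. Choose a smooth periodic $g$ with $\tau_-\leq g''\leq\tau_+$ and $g''\in\{\tau_-,\tau_+\}$ outside short intervals. Choose a cutoff $0\leq\chi\leq1$ equal to $1$ on most of the square. The potentials
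\[
\Phi=k^{-2}\chi\, g(k(n_0t+n_1x))\,\xi,\qquad \psi=k^{-1}\chi\, g'(k(n_0t+n_1x))\,\zeta
\]
give $Y=\chi g''Z+O(1/k)$. For large $k$ the field $A_0+Y$ stays close to the segment. Outside a set of small measure it equals one of the endpoints, in nearly the correct proportions. We repeat the construction for the later splittings, on finitely many squares where the field is constant.

2) Let $A$ map a square $S$ into a compact subset of $\cV$ and be continuous almost everywhere. At a point of continuity $z$, apply 1) to $A(z)$. Divide a square $S'$ centered at $z$ into $k^2$ equal squares and put a rescaled copy of $Y$ in each. If $S'$ is small, then for every $k$ the perturbed field takes values in a compact subset of $\cV$, and $d$ has mean less than $\eps$ on $S'$. By Vitali's theorem, finitely many disjoint squares $S'$ cover as much of $S$ as we wish. We obtain perturbations $Y_k\rightharpoonup0$ in $L^2(S)$ such that $A+Y_k$ has the same properties as $A$ and $\int_Sd(A+Y_k)<2\eps|S|$.

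3) Iterating 2), we find fields $A_j$ on $S$ with $\int_S d(A_j)\to0$, such that the $i$-th and $j$-th increments of the component $U_j$ have $L^2$ inner product at most $2^{-i-j}$ in absolute value for $i\neq j$. Since $\int_S\eta(U_j)\leq\int_SE_j=\int_SE$, the $U_j$ are bounded in $L^2$. The squared norms of the increments are therefore summable, and $U_j$ converges in $L^2$. By the definition of $d$, the fields $A_j$ converge in $L^1(S)$ to a field $A'$ with values in $K$, and $\int_S|A'|\leq C\int_S(1+|E|)$. The difference $A'-A$, extended by zero, solves \eqref{linear}.

4) Now let $A$ be a subsolution. Consider the open set of points in $\{t>0\}$ that have a neighborhood mapped by $A$ into a compact subset of $\cV$. Almost everywhere in this set $A$ is continuous, because $K\cap\cV=\emptyset$. Almost everywhere outside it, $A\in K$. Tile it by countably many closed squares and apply 3) in each. The sum of the corrections converges in $L^1_{\rm loc}(\Pi)$ and solves \eqref{linear} on $\RR\times\TT$. We obtain a $K$-valued subsolution with the same data. The $L^\infty_tL^2_x$ bound follows from test functions $\chi=\chi(t)$.
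\end{proof}

\section{The hull of the constitutive set}\label{sect-hull}

Let $H(a,v)$ solve
\begin{equation}\label{flow}
H_a=\sqrt{\Delta H},\qquad H(0,\cdot)=W,
\end{equation}
on $[0,a_0]\times\RR^m$. Here and below, $\nabla$, $D^2$ and $\Delta$ applied to $H$ refer to $v$. To construct $H$, solve the quasilinear equation $p_a=\Delta\sqrt p$ with $p(0,\cdot)=\Delta W$ \cite[Chapter V]{lsu}, and put $H=W+\int_0^a\sqrt p$. By the maximum principle there are constants with $c_0\leq h_-\leq H_a\leq h_+$. By Schauder estimates, $H-W$ and all its derivatives are bounded. We take $a_0$ so small that $D^2H\geq\frac34c_0^2I$, and we set $\beta_0=c_0^3/(4h_+)$.

\begin{theorem}\label{thm-tube}
If $a_0$ is small enough, there is a reducible set $\cV$ with the following properties for each $a\in(0,a_0]$.
\begin{enumerate}
\item[1)] $\cV$ contains every $A$ with $\sigma=\nabla H(a,v)$, $E=\frac12|u|^2+H(a,v)$ and $|q+u\cdot\sigma|<\beta_0a$.
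\item[2)] For some $\delta_a>0$, $\cV$ contains every $A$ with
\begin{equation}\label{tube}
|\sigma-\nabla H(a,v)|+\big|E-\tfrac12|u|^2-H(a,v)\big|+|q+u\cdot\sigma|<\delta_a.
\end{equation}
\end{enumerate}
\end{theorem}

The proof, given at the end of the section, rests on three lemmas.

\subsection{Near a non-degenerate point}

We use on $\LL$ the coordinates $v$, $u$ and
\[
R=\sigma-\nabla W(v),\qquad e=E-\eta(U),\qquad Q=q+u\cdot\sigma.
\]
There is $\rho>0$ such that, within distance $3\rho$ of any $\gamma$-non-degenerate point $v_*$, all points are $\gamma/2$-non-degenerate. In these balls $c_i,r_i,N_i,\omega$ are smooth, with bounds independent of $v_*$. There we replace $(R,e)$ by $(\alpha_1,\dots,\alpha_m,\theta)$, where
\[
R=\sum_i\alpha_iN_i(v),\qquad\theta=e-\omega(v)\cdot R.
\]
For small $\ell>0$ define the open set
\[
O_\ell(v_*)=\Big\{|v-v_*|<2\rho-\sqrt\ell,\quad \tfrac12\ell^2<\alpha_i<2\ell^2\ \text{ for all }i,\quad|\theta|<\ell^3,\quad|Q|<\tfrac14c_0^3\ell^2\Big\}.
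\]
On this set $e=\theta+\sum\alpha_ic_i^2>0$ and $d\leq C\ell^2(1+|u|)$. For $m=1$, the next lemma corresponds to \cite[Theorem 4.4]{lp}.

\begin{lemma}\label{lem-local}
There are $\ell_0,C>0$, independent of $v_*$, such that for $\ell<\ell_0$ every $A\in O_\ell(v_*)$ is the barycenter of a laminate whose atoms $A'$ lie in $O_{\ell^{5/4}}(v_*)$ and satisfy $|U'-U|\leq C\ell$.
\end{lemma}

\begin{proof}
1) We first describe one splitting of a point $A$ with $R=O(\ell^2)$. Fix an index $i$, a sign $\iota$, and numbers $\mu_2\in[\ell^2/4,2\ell^2]$ and $\mu_3=O(\ell^3)$. Put $\bar\tau=\mu_3/(2\mu_2)$. The roots $\tau_-<0<\tau_+$ of $\tau^2=2\bar\tau\tau+\mu_2$ are $O(\ell)$, and their midpoint is $\bar\tau$. Let $\av\cdot$ be the average over the two roots for which $\av\tau=0$. Then $\av{\tau^2}=\mu_2$ and $\av{\tau^3}=\mu_3$. Square brackets denote the difference of the values at $\tau_+$ and $\tau_-$. Write $r=r_i(v)$, $c=c_i(v)$ and
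\[
\xi=r_i(v+\bar\tau r),\qquad s=\iota\, c_i(v+\bar\tau r),\qquad A_\tau=A+\tau(\xi,-s\xi,s^2\xi,\zeta,s\zeta).
\]
The number $\zeta$ enters $\theta_\tau$ only through the term $\tau\zeta$, so we can choose it to make $[\theta]=0$. We claim that, for $\tau=\tau_\pm$,
\begin{equation}\label{split}
\alpha_{j,\tau}=\alpha_j-\delta_{ij}\mu_2+O(\ell^3),\qquad
\theta_\tau=\theta-\tfrac1{12}\kappa_i\mu_3+O(\ell^4),\qquad
Q_\tau=Q-\iota c^3\mu_2+O(\ell^3).
\end{equation}

By the midpoint rule, $[R]=[\tau]\big(s^2\xi-D^2W(v+\bar\tau\xi)\xi\big)+O(\ell^3)=O(\ell^3)$. We also have
\[
\xi=r+\bar\tau\nabla_rr+O(\ell^2),\quad s^2=c^2+\bar\tau D^3W(r,r,r)+O(\ell^2),\quad D^2W(v)(\xi,\xi)=c^2+O(\ell^2).
\]
Taylor's formula at $v$ now gives
\begin{align*}
R-\av{R_\tau}&=\av{\nabla W(v+\tau\xi)}-\nabla W(v)\\
&=\mu_2N_i+\mu_3\big(\tfrac12D^3W(r,\nabla_rr,\cdot)+\tfrac16D^4W(r,r,r,\cdot)\big)+O(\ell^4),\\
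e-\av{e_\tau}&=\av{W(v+\tau\xi)}-W(v)+\tfrac12s^2\mu_2=c^2\mu_2+\tfrac5{12}\mu_3D^3W(r,r,r)+O(\ell^4).
\end{align*}
The first formula in \eqref{split} follows. Since $R_\tau=O(\ell^2)$ and $[R]=O(\ell^3)$, we have $\av{\omega(v+\tau\xi)\cdot R_\tau}=\omega(v)\cdot\av{R_\tau}+O(\ell^4)$. Together with $\omega\cdot N_i=c^2$, $[\theta]=0$ and \eqref{kappa}, this proves the second formula. Finally, direct computation gives $\av{Q_\tau}=Q-s^3\mu_2$ and
\[
[Q]=s\big([e]+[W]-\tfrac12(\sigma_{\tau_+}+\sigma_{\tau_-})\cdot[v]\big).
\]
Here $[e]=[\omega\cdot R]=O(\ell^3)$. The remaining terms add up to $O(\ell^3)$, by the trapezoidal rule and $R_\tau=O(\ell^2)$. This proves the third formula.

2) Let $A\in O_\ell(v_*)$. Put $\mu_2^i=\alpha_i-\ell^{5/2}\in[\ell^2/4,2\ell^2]$ and $Q_*=\sum_i c_i(v)^3\mu_2^i$, so that $|Q|<Q_*$. Split $A$ in the direction $(0,0,0,0,1)$ into the two points with $Q=\iota Q_*$, $\iota=\pm1$. To each of them apply 1) successively for $i=1,\dots,m$, with the sign $\iota$ and $\mu_2=\mu_2^i$. Take $\mu_3=12\theta/\kappa_1$ for $i=1$, and $\mu_3=0$ for $i>1$. By \eqref{split}, the final atoms satisfy
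\[
U'=U+O(\ell),\qquad\alpha_i'=\ell^{5/2}+O(\ell^3),\qquad\theta'=O(\ell^4),\qquad Q'=O(\ell^3).
\]
They lie in $O_{\ell^{5/4}}(v_*)$ for small $\ell$, because $\ell^3=o(\ell^{5/2})$, $\ell^4=o(\ell^{15/4})$ and $\ell=o(\ell^{1/2}-\ell^{5/8})$.
\end{proof}

Let $O$ be the union of the sets $O_\ell(v_*)$, and $G$ the union of the balls $B_\rho(v_*)$, over all $\ell<\ell_0$ and all $\gamma$-non-degenerate $v_*$.

\subsection{Near an arbitrary point}

To reach the remaining states we add to \eqref{flow} a source supported over $G$:
\[
H^g_a=\sqrt{\Delta H^g}+g,\qquad H^g(0,\cdot)=W,\qquad g\in C_c^\infty((0,a_0)\times G).
\]
The linearization of this problem is
\begin{equation}\label{lin-par}
w_a-b\,\Delta w=\varphi,\qquad w(0,\cdot)=0,
\end{equation}
with $b=1/(2\sqrt{\Delta H^g})$. Let $\|\cdot\|$ be the norm of the parabolic H\"older space $C^{1/4,1/2}([0,a_0]\times\RR^m)$. For $\varphi$ in this space, \eqref{lin-par} has a unique solution $w_\varphi\in C^{5/4,5/2}$ \cite[Chapter IV]{lsu}. By the inverse function theorem, $g\mapsto H^g-H$ is a $C^1$ map from a ball $\|g\|<\eps_0$ into $C^{5/4,5/2}$. We may assume that $D^2H^g\geq\frac12c_0^2I$ on this ball. For $g$ as above, $H^g-H$ is smooth with bounded derivatives, and it vanishes until $a$ reaches the support of $g$.

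We call $g\in C_c^\infty((0,a_0)\times G)$ \emph{admissible} if
\[
\|g\|<\eps_0\qquad\text{and}\qquad\sup_{a,v}\ a^{-2}\big(|H^g-H|+|\nabla H^g-\nabla H|\big)<1.
\]
This is an open condition in every finite-dimensional space of sources. For admissible $g$ and $|\beta|<\beta_0$ put
\[
X^{g,\beta}(a,U)=\big(v,\ u,\ \nabla H^g,\ \tfrac12|u|^2+H^g,\ -u\cdot\nabla H^g+\beta a\big).
\]
If $v\in G$ and $h=\sqrt{\Delta W(v)}$, then this point has $R=(a/h)\sum N_i+O(a^2)$ and $e=ah+O(a^2)$. Hence $\alpha_i=a/h+O(a^2)$, $\theta=O(a^2)$ and $Q=\beta a$, with constants depending only on $W$. Taking $\ell^2=a/h$, we see that $a_0$ can be fixed so small that
\begin{equation}\label{inO}
X^{g,\beta}(a,U)\in O\qquad\text{whenever }v\in G,\ 0<a\leq a_0.
\end{equation}
We also require $a_0<h_-$, so that $H^g>W$ for $a>0$. Let $\cU$ be the union of $O$ and of all points $X^{g,\beta}(a,U)$ with $g$ admissible, $|\beta|<\beta_0$, $0<a\leq a_0$ and $U\in\RR^{2m}$. Let $\cV$ be the set of barycenters of laminates supported in $\cU$.

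\begin{lemma}\label{lem-control}
Let $b$ be smooth and bounded with all its derivatives, and let $\inf b>0$. Let $0<a_1\leq a_0$, $I=(a_1/3,2a_1/3)$, $v_1\in\RR^m$, and let $B\subset\RR^m$ be a ball. Then the map $\varphi\mapsto(w_\varphi,\nabla w_\varphi)(a_1,v_1)$ takes $C_c^\infty(I\times B)$ onto $\RR^{1+m}$.
\end{lemma}

\begin{proof}
Suppose that $(\lambda_0,\lambda)$ annihilates the image. Let $\Gamma(a_1,v_1;a,v)$ be the fundamental solution of \eqref{lin-par}. The function $P(a,v)=(\lambda_0+\lambda\cdot\nabla_{v_1})\Gamma$ solves the adjoint equation $P_a+\Delta(bP)=0$ for $a<a_1$, and vanishes on $I\times B$. A solution of a second order parabolic equation with smooth coefficients in $I\times\RR^m$ that vanishes on $I\times B$ vanishes on all of $I\times\RR^m$ \cite{ss}. On the other hand, affine functions of $v$ solve $w_a=b\Delta w$, so $\int\Gamma\,dv=1$ and $\int\Gamma v\,dv=v_1$. The Gaussian bounds on $\nabla_{v_1}\Gamma$ allow us to differentiate these identities. For $a\in I$ we get $\lambda_0=\int P\,dv=0$ and $\lambda_0v_1+\lambda=\int Pv\,dv=0$.
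\end{proof}

\begin{lemma}\label{lem-red}
The set $\cV$ is reducible.
\end{lemma}

\begin{proof}
1) Consider a point $X^{g,\beta}(a_1,U_1)$. Lemma~\ref{lem-control}, with $B\subset G$, gives $\varphi_0,\dots,\varphi_m$ for which the $C^1$ map
\[
(U,\beta',p)\mapsto X^{g+\sum p_j\varphi_j,\,\beta'}(a_1,U)
\]
has an invertible derivative at $(U_1,\beta,0)$. Thus $\cU$ is open. Translating laminates, we see that $\cV$ is open. It is $\Lambda$-convex by its definition, and it lies in the convex set $\{E>\eta(U)\}$.

2) For $A\in\cV$, let $f(A)$ be the infimum of $\av{\nu,d}$ over laminates in $\cV$ with barycenter $A$. We must show that $f=0$. The function $f$ is $\Lambda$-convex and $0\leq f\leq d$. Since $\Lambda$ spans $\LL$, it is separately convex in suitable coordinates, and hence continuous. Iterating Lemma~\ref{lem-local} shows that $f=0$ on $O$. By $\Lambda$-convexity, it remains to prove that $f\circ X=0$ for each $X=X^{g,\beta}$.

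3) In this step and the next, $c_i^2$ and $r_i$ are the eigenvalues and any orthonormal eigenvectors of $D^2H^g$ at the point in question, and $h^2=\sum c_i^2=\Delta H^g$. For $s=\pm c_i$ let $z_i^\pm=(r_i,-sr_i)$. Differentiating $X$ with respect to $U$, we find
\begin{align*}
DX\,z_i^\pm&=(r_i,-sr_i,s^2r_i,\zeta,s\zeta)\in\Lambda,\qquad\text{where }\zeta=(\nabla H^g-su)\cdot r_i,\\
D^2X(z_i^\pm,z_i^\pm)&=\big(0,\ 0,\ D^3H^g(r_i,r_i,\cdot),\ 2c_i^2,\ 2s^3-D^3H^g(r_i,r_i,u)\big).
\end{align*}
Put $\hat\beta=\beta h/\sum c_i^3$. Then $|\hat\beta|\leq1$, because $\sum c_i^3/h\geq c_0^2/2\geq\beta_0$. Define a degenerate elliptic operator in the variable $U$ by
\[
L\phi=\frac1{4h}\sum_{i,\pm}(1\pm\hat\beta)\,D^2\phi(z_i^\pm,z_i^\pm).
\]
Its coefficients are bounded; their continuity will not be needed. The formulas above give $LX=(0,0,\nabla h,h,\beta-u\cdot\nabla h)$. Hence $LX=X_a$ when $(a,v)\notin\supp g$. At such points, every smooth function $\tilde f$ that is $\Lambda$-convex near $X(a,U)$ satisfies
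\begin{equation}\label{subsol}
(\del_a-L)(\tilde f\circ X)\leq0.
\end{equation}

4) Let $\psi=\eps(1+|U|^2+C_1a)$, with $C_1$ so large that $(\del_a-L)\psi>0$. Suppose that $f\circ X>\psi$ at some point. We have $f\circ X\leq d\circ X\leq Ca(1+|u|)$. So this point lies in a cylinder $[a',a_0]\times\{|U|\leq M\}$, $a'>0$, on whose bottom and side $f\circ X<\psi$. By \eqref{inO}, this inequality also holds where $(a,v)\in\supp g$. Let $\tilde f$ be a mollification of $f$ at a small enough scale. It is smooth and $\Lambda$-convex near the image of the cylinder. The maximum of $\tilde f\circ X-\psi$ is then attained away from the bottom, the side and $\supp g$. At the maximum point $(\del_a-L)(\tilde f\circ X-\psi)\geq0$, contradicting \eqref{subsol}. Thus $f\circ X\leq\psi$, and we let $\eps\to0$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm-tube}.}
Part 1) holds because $g=0$ is admissible. For part 2), fix $a=a_1$, let $I=(a_1/3,2a_1/3)$, and take $b=1/(2\sqrt{\Delta H})$. We claim that for every $v_1$ there is a linear map $J\mapsto\varphi_J$ from $\RR^{1+m}$ to $C_c^\infty(I\times G)$ such that
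\[
(w_{\varphi_J},\nabla w_{\varphi_J})(a_1,v_1)=J,\qquad\|\varphi_J\|\leq C|J|,
\]
with $C$ independent of $v_1$.

Otherwise the best constant tends to infinity along a sequence $v_n$. Choose $\gamma$-non-degenerate points $v_n^*$ with $|v_n-v_n^*|\leq1/\gamma$. Along a subsequence, $v_n-v_n^*$ converges, and $b(a,\cdot+v_n^*)$ converges locally with all derivatives. Lemma~\ref{lem-control}, applied to the limits, gives $m+1$ sources in $C_c^\infty(I\times B_\rho(0))$ whose images form a basis of $\RR^{1+m}$. By Schauder estimates and uniqueness, the images of the same sources for the $n$-th translated problem converge to this basis. So the constants are bounded along the subsequence, and the claim follows.

The continuous map $J\mapsto(H^{\varphi_J}-H,\nabla H^{\varphi_J}-\nabla H)(a_1,v_1)$ equals $J+o(|J|)$, and $\varphi_J$ is admissible for small $|J|$, both uniformly in $v_1$. By Brouwer's theorem, the values taken with admissible sources cover a ball about $0$ whose radius is independent of $v_1$. As $\beta$ is free, $\cU$ contains the set \eqref{tube} for some $\delta_a>0$. \qed

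\section{Subsolutions for arbitrary data}\label{sect-sub}

From now on, $\cV$ is the set in Theorem~\ref{thm-tube}.

\begin{theorem}\label{thm-sub}
For every $U_0\in L^2(\TT)$ and $a\in(0,a_0]$ there is a subsolution with data $U_0$ and $E_0=\frac12|u_0|^2+H(a,v_0)$.
\end{theorem}

Our unknown will be $V=(V^0,V^1)\in\RR^m\times\RR^m$, viewed as $m$ vector fields in the plane of $(z_0,z_1)=(t,x)$. Its symmetric gradient is $(\cE V)^{ij}=\frac12(\del_jV^i+\del_iV^j)$. We use three facts about planar fields of bounded deformation, that is, fields for which $\cE V$ is a measure.
\begin{enumerate}
\item[(F1)] A sequence with $V_k$ and $\cE V_k$ bounded in $L^1_{\rm loc}$ is precompact in $L^1_{\rm loc}$ \cite{temam}.
\item[(F2)] $\|V\|_{L^2}\leq C|\cE V|(\RR^2)$ for compactly supported $V$. On any square $S$ there is an affine map $\pi$ with $\|V-\pi\|_{L^2(S)}\leq C|\cE V|(S)$, where $C$ does not depend on $S$ \cite{temam}.
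\item[(F3)] For almost every $z$ there is an affine map $\pi$ with $\fint_{B_r(z)}|V-\pi|^2=o(r^2)$ \cite{gr}.
\end{enumerate}

\subsection{A regularization with bounded stress}

Let $H^*$ be the Legendre transform of $H(a,\cdot)$. It is uniformly convex and has a bounded Hessian. Put
\[
\phi^0(V)=H^*(V^0)+\tfrac12|V^1|^2,\quad\phi^1(V)=V^0\cdot V^1,\quad
\sA(V)=\Big(\frac{\del\phi^j}{\del V^i}\Big)=\begin{pmatrix}\nabla H^*(V^0)&V^1\\V^1&V^0\end{pmatrix}.
\]
With $V=(\nabla H(a,v),-u)$, the equation $\operatorname{div}\sA(V)=0$ is system \eqref{claw} for the energy $H(a,\cdot)$. Fix a small $\delta>0$, and let $F(\xi)=\delta\sqrt{1+|\xi|^2}$ on symmetric tensors, so that $|F'|\leq\delta$. Constants in this section may depend on $\delta$.

Let $\mathcal H_k$ be the space of fields in $H^1((0,k)\times\TT)$ that vanish at $t=k$, and let $\tilde U_0=(v_0,-u_0)$. We look for $V_k\in\mathcal H_k$ such that, with $\sT_k=F'(\cE V_k)$,
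\begin{equation}\label{reg}
\iint\big(\sA(V_k)-\sT_k-k^{-1}\nabla V_k\big):\nabla\zeta+\int\tilde U_0\cdot\zeta(0,\cdot)=0\qquad\text{for all }\zeta\in\mathcal H_k.
\end{equation}
The energy density and flux are
\[
J_k^j=\sum_iV_k^i\cdot\big(\sA(V_k)-\sT_k\big)^{ij}-\phi^j(V_k),\qquad j=0,1.
\]
Note that $J_k^0\geq|V_k|^2/C-C$.

\begin{lemma}\label{lem-compact}
For large $k$, problem \eqref{reg} has a solution. Along a subsequence, $V_k\to V$ in $L^2_{\rm loc}(\Pi)$, $\sT_k\to\sT$ weakly$^*$ in $L^\infty$, and $k^{-1/2}\nabla V_k$ is bounded in $L^2_{\rm loc}$. The field $V$ has locally bounded deformation. The vector $J$ formed from $V$ and $\sT$ satisfies
\begin{equation}\label{Jineq}
\iint J\cdot\nabla\chi+\int E_0\,\chi(0,\cdot)\geq0\qquad\text{for all }0\leq\chi\in C_c^\infty(\Pi).
\end{equation}
\end{lemma}

\begin{proof}
1) We have $\sA(V):\nabla V=\operatorname{div}\phi(V)$. Hence, for any $V_k\in\mathcal H_k$ and Lipschitz $\chi$, the left-hand side of \eqref{reg} with $\zeta=\chi V_k$ equals
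\begin{equation}\label{identity}
\begin{aligned}
\iint J_k\cdot\nabla\chi&-\iint\chi\big(\sT_k:\cE V_k+k^{-1}|\nabla V_k|^2\big)-k^{-1}\iint\nabla V_k:(V_k\otimes\nabla\chi)\\
&+\int_{t=0}\big(\tilde U_0\cdot V_k-\phi^0(V_k)\big)\chi+\phi^0(0)\int_{t=k}\chi.
\end{aligned}
\end{equation}
Here $\tilde U_0\cdot V_k-\phi^0(V_k)\leq E_0$ by Young's inequality, and $\sT_k:\cE V_k\geq\delta(|\cE V_k|-1)_+$. For $\chi=e^{-t}$ and large $k$, the expression \eqref{identity} is therefore at most
\begin{equation}\label{coercive}
C-C^{-1}\iint e^{-t}\big(|V_k|^2+|\cE V_k|+k^{-1}|\nabla V_k|^2\big),
\end{equation}
with $C$ independent of $k$. Replacing $\zeta$ by $-e^{-t}\zeta$ in \eqref{reg} thus defines a coercive operator from $\mathcal H_k$ to its dual. It is bounded and continuous. It is pseudomonotone, because its principal part is strongly monotone in $\nabla V_k$ and $\mathcal H_k$ embeds compactly in $L^2$. Such an operator is onto \cite[Chapter 2]{lions}. So a solution exists, and the integral in \eqref{coercive} is bounded independently of $k$. By (F1), a subsequence converges in $L^1_{\rm loc}$ to a field $V$ of locally bounded deformation.

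2) Pass to a further subsequence so that $|V_k-V|^2\rightharpoonup\nu$ and $|\cE V_k|+|\cE V|\rightharpoonup\mu$ as measures on $\Pi$. Take $\chi=\min\{r,(t_0+r-t)_+\}$ in \eqref{identity}. This gives
\[
\limsup_k\int_{t_0}^{t_0+r}\!\!\int_\TT J_k^0\leq r\int_\TT E_0 .
\]
Consequently the $\nu$-measure of any time slab of height $r$ is at most $Cr$. In particular $\nu(\{t=0\})=0$. For a cutoff $0\leq\chi\leq1$ supported in $\{t>0\}$, apply (F2) to $\chi(V_k-V)$. In the limit we get $(\int\chi^2d\nu)^{1/2}\leq C\int\chi\,d\mu$. If the support has diameter at most $r$, it follows that $\int\chi^2d\nu\leq C\sqrt r\int\chi\,d\mu$. We sum this over a cover of a compact set with bounded overlap and let $r\to0$. Thus $\nu=0$.

3) Now $J_k\rightharpoonup J$ in $L^1_{\rm loc}(\Pi)$, and \eqref{Jineq} follows from \eqref{identity}.
\end{proof}

\subsection{Partial regularity}

To apply Proposition~\ref{prop-ci} we need continuity almost everywhere. The proof follows the usual pattern for functionals of linear growth (compare \cite{ag,gm}). The term $\sA(V)$ is controlled by the relative entropy identity.

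\begin{lemma}\label{lem-reg}
The fields $V$ and $\sT$ are continuous on an open subset of $\Pi$ of full measure.
\end{lemma}

\begin{proof}
For a disc $B_r(z)\subset\{t>0\}$ with $r<1/2$ and an affine map $\pi$, define $\lambda=\lambda(z,r,\pi)>0$ by
\[
\lambda^2=r+r^{-2}\fint_{B_r(z)}|V-\pi|^2.
\]
We assume $|\nabla\pi|\leq M$, and constants may depend on $M$. Let $\Psi(\xi)=\min\{|\xi|,|\xi|^2\}$. For $|\xi|\leq M$, the increment $D=F'(\xi+\xi')-F'(\xi)$ satisfies
\begin{equation}\label{Fineq}
D:\xi'\geq\Psi(\xi')/C,\qquad|D|^2+|D-F''(\xi)\xi'|\leq C\Psi(\xi').
\end{equation}
Indeed, $F''$ is positive definite at each point, and $F',F'',F'''$ are bounded.

1) Put $Y_k=V_k-\pi$. We claim that
\begin{equation}\label{cacc}
\limsup_k\fint_{B_{r/2}(z)}\Psi(\cE Y_k)\leq C\lambda^2.
\end{equation}
Test \eqref{reg} with $\chi^2Y_k$, where $\chi$ is a standard cutoff between $B_{r/2}$ and $B_r$. Since $k^{-1/2}\nabla V_k$ is bounded in $L^2_{\rm loc}$, we get
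\[
\int\big(\sT_k-F'(\cE\pi)\big):\nabla(\chi^2Y_k)\leq\int\sA(V_k):\nabla(\chi^2Y_k)+o(1).
\]
By \eqref{Fineq} and Cauchy's inequality, the left-hand side is at least
\[
C^{-1}\int\chi^2\Psi(\cE Y_k)-Cr^{-2}\int_{B_r}|Y_k|^2.
\]
On the right, integration by parts gives $\int\sA(\pi):\nabla(\chi^2Y_k)\leq C\int_{B_r}|Y_k|$. For the rest we use the identity
\begin{align*}
\big(\sA(V_k)-\sA(\pi)\big):\nabla Y_k={}&\operatorname{div}\big(\phi(V_k)-\phi(\pi)-D\phi(\pi)Y_k\big)\\
&-\big(\sA(V_k)-\sA(\pi)-D\sA(\pi)Y_k\big):\nabla\pi.
\end{align*}
As $D\sA$ is bounded, the right-hand side of the inequality is at most $C\int_{B_r}(|Y_k|^2/r+|Y_k|)+o(1)$. Since $|Y_k|\leq|Y_k|^2/r^2+r^2$, this proves \eqref{cacc}.

2) There are $\vartheta\in(0,1/8)$ and $\lambda_*,C_*>0$, depending on $M$, with the following property. If $\lambda=\lambda(z,r,\pi)\leq\lambda_*$, then some affine $\pi'$ satisfies
\begin{equation}\label{decay}
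\lambda(z,\vartheta r,\pi')\leq\lambda/2,\qquad|\nabla\pi'-\nabla\pi|\leq C_*\lambda.
\end{equation}
It suffices to verify \eqref{decay} along a subsequence of any sequence $(z_j,r_j,\pi_j)$ with $\lambda_j\to0$, with $\vartheta$ and $C_*$ independent of the sequence. On the unit disc set
\[
y_j(z)=\frac{(V_{k_j}-\pi_j)(z_j+r_jz)}{r_j\lambda_j}.
\]
We take $k_j$ so large that replacing $V_{k_j}$ by $V$ changes $y_j$ by $o(1)$ in $L^2(B_1)$, and that
\[
\int_{B_{1/2}}\Psi(\lambda_j\cE y_j)\leq C\lambda_j^2,\qquad k_j^{-1}\fint_{B_{r_j}(z_j)}|\nabla V_{k_j}|\leq\lambda_j^2.
\]
Then $\|y_j\|_{L^2(B_1)}\leq C$. Splitting according to whether $\lambda_j|\cE y_j|\leq1$, we write $\cE y_j$ on $B_{1/2}$ as a term bounded in $L^2$ plus a term of size $O(\lambda_j)$ in $L^1$. Apply (F2) on each square of a grid of small mesh $h$, and add the squares of the inequalities. This shows that $y_j$ lies within $C(h+\lambda_j)$, in $L^2(B_{1/4})$, of the finite-dimensional space of maps that are affine on each square. Hence a subsequence converges in $L^2(B_{1/4})$ to some $y$. We may also assume that $\cE\pi_j\to\xi$.

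Rescale \eqref{reg} to the unit disc, and subtract the constants $\sA(\pi_j(z_j))$ and $F'(\cE\pi_j)$. The mean of $|\sA(V_{k_j})-\sA(\pi_j(z_j))|$ is $O(r_j)=O(\lambda_j^2)$. Using \eqref{Fineq}, we find
\[
\int F''(\cE\pi_j)\cE y_j:\nabla\zeta=O(\lambda_j)\qquad\text{for each }\zeta\in C_c^\infty(B_{1/4}).
\]
So $y$ solves $\operatorname{div}(F''(\xi)\cE y)=0$. This system has constant coefficients and is elliptic, uniformly for $|\xi|\leq M$. By interior estimates, the affine Taylor polynomial $\bar y$ of $y$ at $0$ satisfies $|\nabla\bar y|\leq C_*$ and $|y-\bar y|\leq C\vartheta^2$ on $B_\vartheta$. With $\pi_j'=\pi_j+r_j\lambda_j\,\bar y((\cdot-z_j)/r_j)$ we obtain
\[
\lambda(z_j,\vartheta r_j,\pi_j')^2\leq(\vartheta+C\vartheta^2+o(1))\lambda_j^2.
\]
This gives \eqref{decay} if $\vartheta$ is small.

3) Let $\bar z$ and $\pi$ be as in (F3), and put $M=|\nabla\pi|+1$. For some small $r$ and all $z$ near $\bar z$ we have $\lambda(z,r,\pi)<\min\{\lambda_*,1/(2C_*)\}$. Then \eqref{decay} can be iterated, since the slopes stay below $M$. We obtain affine maps $\pi_{z,j}$ with $\lambda(z,\vartheta^jr,\pi_{z,j})\leq C2^{-j}$. By Campanato's criterion, $V$ has a H\"older continuous gradient near $\bar z$, and $\nabla\pi_{z,j}\to\nabla V(z)$. By \eqref{Fineq} and \eqref{cacc}, the mean of $|\sT-F'(\cE\pi_{z,j})|^2$ over $B_{\vartheta^jr/2}(z)$ tends to zero. Thus $\sT=F'(\cE V)$ almost everywhere near $\bar z$.
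\end{proof}

\paragraph{Proof of Theorem~\ref{thm-sub}.}
The tensor $\sT$ is symmetric, so we can define $A=(v,u,\sigma,E,q)$ by
\[
\begin{pmatrix}v&-u\\-u&\sigma\end{pmatrix}=\sA(V)-\sT,\qquad(E,q)=J.
\]
Conditions 1) and 2) of Definition~\ref{def-sub} follow from the limit of \eqref{reg} and from \eqref{Jineq}. Since $|\sT|\leq\delta$, the quantities $v-\nabla H^*(V^0)$, $u+V^1$ and $\sigma-V^0$ are bounded by $\delta$. Hence $\sigma-\nabla H(a,v)=O(\delta)$, and
\begin{align*}
E-\tfrac12|u|^2-H(a,v)&=-\tfrac12|u+V^1|^2-\big(H(a,v)+H^*(V^0)-V^0\cdot v\big)=O(\delta^2),\\
q+u\cdot\sigma&=(u+V^1)\cdot(\sigma-V^0)=O(\delta^2).
\end{align*}
These constants depend only on $H$. So \eqref{tube} holds if $\delta$ was chosen small, and $A$ takes values in $\cV$. Lemma~\ref{lem-reg} gives condition 3). \qed

\paragraph{Proof of Theorem~\ref{thm-all}.}
Choose $a\leq\min\{a_0,\eps/h_+\}$, so that $H(a,\cdot)\leq W+\eps$. Apply Theorem~\ref{thm-sub} and Proposition~\ref{prop-ci}. \qed

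\section{Entropy solutions for generic data}\label{sect-data}

To remove the initial jump we need a subsolution that starts in $K$ and, after a short time, has a positive excess of energy everywhere. We regard $H(a,v)$ as the internal energy of a thermoelastic material with specific entropy $a$. Shocks raise $a$ on some short intervals. The freedom in $q$ given by part 1) of Theorem~\ref{thm-tube} then lets us spread this excess over the circle.

For short times we rely on the small variation theory. Let $\TV_L(Y)$ be the supremum of the variation of $Y$ over intervals of length $L$.

\begin{proposition}[Bianchini--Bressan \cite{bb}]\label{prop-bb}
Consider a smooth system of conservation laws that is strictly hyperbolic near a compact set $\cC$. There are $\delta_1,C_1>0$ with the following property. For any $L>0$, every datum $Y_0$ with values in $\cC$ and $\TV_L(Y_0)<\delta_1$ has a weak solution $Y$ for $0\leq t\leq L/C_1$, with
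\[
\TV_L(Y(t))+\sup|Y(t)-Y_0|\leq C_1\TV_L(Y_0).
\]
In $L^1_{\rm loc}$, $Y(t)$ depends continuously on $t$ and $Y_0$. Locally, $Y$ is the limit as $\nu\to0$ of solutions of the system with viscosity $\nu Y_{xx}$, whose variation is uniformly small. It is continuous at almost every point.
\end{proposition}

\begin{proof}
Extend the datum by constants outside an interval of length $L$, and apply \cite[Theorem 1]{bb} with a compact neighborhood of $\cC$. By the finite speed of propagation \cite[Sections 12, 13]{bb}, the solutions obtained from different intervals agree on the overlaps of their middle halves for $t\leq L/C_1$. This proves all but the last statement.

For $\eps>0$, consider the closed set of points at which the essential oscillation of $Y$ is at least $\eps$. Suppose that $Y(t,\cdot)$ is continuous at $x$. The same estimates, restarted at time $t$, show that this set misses a small open triangle whose base is centered at $(t,x)$. So $(t,x)$ is not a point of density of the set. Almost every $(t,x)$ is of this kind, and hence the set has measure zero.
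\end{proof}

We extend $H$ smoothly to slightly negative $a$, and apply the proposition to two systems. The first has unknowns $(v,u,E)$:
\begin{equation}\label{thermo}
v_t-u_x=0,\qquad u_t-\sigma_x=0,\qquad E_t-(u\cdot\sigma)_x=0,
\end{equation}
where $a$ is defined by $E=\frac12|u|^2+H(a,v)$, and $\sigma=\nabla H(a,v)$. At $a=0$ its speeds are $0$ and $\pm c_i$. The second has unknowns $(v,u,y_0,\dots,y_3)$:
\begin{equation}\label{extended}
v_t-u_x=0,\qquad u_t-\nabla H(y_0y_1+y_2+y_3,\,v)_x=0,\qquad\del_ty_j+s_j\del_xy_j=0,
\end{equation}
where $(s_0,\dots,s_3)=(0,2s,s,-s)$ and $s=\beta_0/(2h_+)\leq c_0/8$. At $y=0$ its speeds are the $s_j$ and $\pm c_i$. For $v\in\Omega$, the two systems are strictly hyperbolic near $a=0$ and $y=0$, respectively.

Fix $\bar U\in AC(\TT;\Omega\times\RR^m)$. Take compact sets $\cC,\cC'\subset\Omega\times\RR^m$ with $\bar U(\TT)\subset\operatorname{int}\cC$ and $\cC\subset\operatorname{int}\cC'$. Let $\delta_1,C_1$ be constants valid both for \eqref{thermo} on $\{U\in\cC,\ a=0\}$ and for \eqref{extended} on $\{U\in\cC',\ |y|\leq y_*\}$, with $y_*>0$ small. Choose $\delta_0\in(0,\delta_1)$ so small that the solutions of \eqref{thermo}, with data in the first set and $\TV_L<\delta_0$, satisfy
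\[
U\in\cC',\qquad|a|<a_0,\qquad\TV_L(U(t))<\delta_1/2.
\]
Then choose $L\leq1$ with $\TV_L(\bar U,\eta(\bar U))<\delta_0$, and put $\tau=L/C_1$. Divide $\TT$ into finitely many intervals $I_k$ of length at most $s\tau$.

Let $\mathcal D$ be the set of $U_0\in AC(\TT;\operatorname{int}\cC)$ such that $\TV_L(U_0,\eta(U_0))<\delta_0$, and such that the solution of \eqref{thermo} with datum $(U_0,\eta(U_0))$ satisfies
\begin{equation}\label{heated}
\int_{I_k}a(\tau,x)\,dx>0\qquad\text{for every }k.
\end{equation}

\begin{lemma}\label{lem-shock}
For the solutions of \eqref{thermo} just described, $a$ is non-decreasing in $t$. The set $\mathcal D$ is open in $AC$, and $\bar U$ belongs to its closure.
\end{lemma}

\begin{proof}
The viscous approximations of \eqref{thermo} satisfy
\[
H_a\,(a_t-\nu a_{xx})=\nu\big(|u_x|^2+D^2H(v_x,v_x)+2a_x\nabla H_a\cdot v_x+H_{aa}a_x^2\big).
\]
For large $n$, adding $\nu nH_aa_x^2$ makes the right-hand side positive definite. Thus $e^{-na}$ is a strictly convex entropy with zero flux, and $(e^{-na})_t\leq0$ in the limit. This proves the first statement. Openness follows from continuous dependence.

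Choose a point in the interior of each $I_k$. Near the value of $\bar U$ at this point, choose a state $U_+$ at which $r_i\cdot\nabla c_i\neq0$ for some $i$. The field of \eqref{thermo} with speed $c_i>0$ is genuinely nonlinear at $(U_+,a=0)$. So there are arbitrarily weak Lax shocks of this family with right state $(U_+,0)$ and left state $(v',u',a')$. Weak Lax shocks strictly dissipate a strictly convex entropy \cite[Chapter VIII]{daf}, and hence $a'>0$. Define $U_-=(v_-,u')$ by $\nabla W(v_-)=\nabla H(a',v')$. The Riemann problem between $(U_-,0)$ and $(U_+,0)$ is solved by a stationary contact discontinuity and this shock, with $a=a'$ between them. This is its vanishing viscosity solution \cite[Section 14]{bb}.

Modify $\bar U$ near each chosen point so that it equals $U_-$ just to the left and $U_+$ just to the right. The change can be made arbitrarily small in supremum and variation. Since $a$ is non-decreasing in $t$, the new datum satisfies \eqref{heated}. Finally, replace each jump by a steep linear ramp. By continuous dependence in $L^1$, condition \eqref{heated} persists. The result lies in $\mathcal D$ and is close to $\bar U$ in $AC$.
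\end{proof}

\begin{lemma}\label{lem-spread}
For every $U_0\in\mathcal D$ there is a subsolution with data $(U_0,\eta(U_0))$.
\end{lemma}

\begin{proof}
1) For $0\leq t\leq\tau$ we take the solution of \eqref{thermo}, with $q=-u\cdot\sigma$. It lies in $K$ where $a=0$. By Theorem~\ref{thm-tube}, it lies in $\cV$ where $a>0$. The function $a(\tau,\cdot)$ has bounded variation. So \eqref{heated} gives points $x_k\in I_k$ and numbers $w,a_*>0$ such that $a(\tau,x)\geq a_*$ for $|x-x_k|\leq2w$.

2) We move the origin of time to $\tau$ and prescribe the excess of energy for $0\leq t\leq\tau$. Let $Z$ be smooth and non-increasing, with $Z=1$ on $(-\infty,w]$ and $Z=0$ on $[2w,\infty)$. Let $S$ be smooth, odd and non-decreasing, with $S=1$ on $[w,\infty)$. Put
\[
P(t,x)=Z(|x|-st)=Z(x-st)+Z(-x-st)-1.
\]
Then $P_t\geq0$ and $s(SP)_x=sS'-P_t$. With $C_2=e^{2s\tau}h_+/h_-$ and a small $\eps>0$, define
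\[
\bar a=\eps\sum\big(P(t,x-x_k)+C_2e^{-2st}S'(x-x_k)\big),\qquad
\bar Q=\eps sh_+\sum S(x-x_k)P(t,x-x_k).
\]
The sums run over the $x_k$ and their integer translates. For small $\eps$ we have
\begin{equation}\label{abar}
0\leq\bar a<a_0,\qquad|\bar Q|\leq\tfrac12\beta_0\bar a,\qquad\bar a(\tau,\cdot)\geq\eps,
\end{equation}
and $\bar a(0,\cdot)$ does not exceed the final value of $a$ in 1). Moreover, for every $h\in[h_-,h_+]$,
\begin{equation}\label{balance}
h\,\bar a_t+\bar Q_x\leq\eps s\big(h_+-2C_2h_-e^{-2st}\big)\sum S'(x-x_k)\leq0.
\end{equation}

3) We can write $\bar a=y_0y_1+y_2+y_3$, where
\begin{align*}
y_0&=\sqrt\eps\,C_2e^{-x}\sum S'(x-x_k),&y_1&=\sqrt\eps\,e^{x-2st},\\
y_2&=\eps\sum\big(Z(x-x_k-st)-Z(-x_k)\big),&y_3&=\eps\sum\big(Z(x_k-x-st)-1+Z(-x_k)\big).
\end{align*}
These sums are locally finite, and the $y_j$ solve the last equations of \eqref{extended}. On bounded intervals they tend to zero with $\eps$, together with their variation. For small $\eps$ we can therefore solve \eqref{extended} for $0\leq t\leq\tau$ on an interval containing two periods, starting from these $y_j$ and the final value of $U$ in 1). The shift $x\mapsto x+1$ changes $y$ into $(y_0/e,\,ey_1,\,y_2-c,\,y_3+c)$ for a constant $c$. This is a symmetry of \eqref{extended} and of its viscous approximation, so the component $U$ of the solution is periodic.

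Put $\sigma=\nabla H(\bar a,v)$, $E=\frac12|u|^2+H(\bar a,v)$ and $q=-u\cdot\sigma+\bar Q$. For the viscous approximations, the corresponding quantities satisfy
\[
E_t-(u\cdot\sigma)_x\leq H_a\bar a_t+\nu(u\cdot u_x+\sigma\cdot v_x)_x-\nu\bar a_x\nabla H_a\cdot v_x.
\]
The approximations of the $y_j$ solve linear equations with constant coefficients, so those of $\bar a$ converge locally in $C^1$. By the bound on the variation, the last two terms tend to zero in the sense of distributions. With \eqref{balance} we conclude that $E_t+q_x\leq0$. By \eqref{abar} and Theorem~\ref{thm-tube}, the field $(v,u,\sigma,E,q)$ lies in $K$ where $\bar a=0$ and in $\cV$ where $\bar a>0$.

4) At the end of 3) we have $E\geq\frac12|u|^2+H(\eps,v)$. We continue for all later times with Theorem~\ref{thm-sub}, taking $a=\eps$. At both junctions the values of $U$ match and the energy does not jump upwards. All three pieces are continuous almost everywhere. Together they form a subsolution.
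\end{proof}

\paragraph{Proof of Theorem~\ref{thm-main}.}
By Lemma~\ref{lem-spread} and Proposition~\ref{prop-ci}, every datum in $\mathcal D$ has a global entropy solution. By Lemma~\ref{lem-shock}, the union of the sets $\mathcal D$ over all $\bar U$ is open and dense. \qed

\section{Examples}\label{sect-ex}

We first show that almost every energy, in the sense of Baire, is an example.

\paragraph{Proof of Theorem~\ref{thm-generic}.}
1) Non-degeneracy at a point depends only on the jet $(D^2W,D^3W,D^4W)$ at that point. A $\gamma$-non-degenerate point remains $\gamma/2$-non-degenerate under uniformly small changes of this jet. So $\cW_*$ is open.

2) Non-degenerate jets are dense. Indeed, first perturb $D^2W$ to make its eigenvalues distinct. Then $\det(N_1,\dots,N_m)$ is a polynomial in $D^3W$. It is non-zero for the cubic form $\sum_i(r_i\cdot v)^3$, so a small change of $D^3W$ makes it non-zero. After this, $\kappa_1$ is a non-constant affine function of $D^4W$, because $\omega\neq0$.

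The jets of a given $W\in\cW$ form a bounded set. Hence there are finitely many non-degenerate jets such that every jet of $W$ is within $\eps$ of one of them. At each point of $\mathbb Z^m$, add to $W$ a polynomial of degree four times a translate of a fixed cutoff, so as to move the jet at that point into this finite set. The change is $O(\eps)$ in each seminorm, and the new function lies in $\cW_*$. So $\cW_*$ is dense.

3) Take a countable base of balls in $\RR^m$, and a countable set of smooth curves that is dense in $AC(\TT;\RR^m)$. For each ball, require that it contain a point where the $c_i$ are distinct and $r_1\cdot\nabla c_1\neq0$. This condition on $W$ is open, and it is dense by a local perturbation as in 2). For each curve, require that the $c_i$ be distinct along it. This condition is open as well. It can be achieved by adding a small quadratic form to $W$, since the symmetric matrices with a multiple eigenvalue form a semialgebraic set of codimension at least two.

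The functions in $\cW_*$ that meet all these requirements form a residual set. For such $W$, Theorem~\ref{thm-main} applies to the set $\Omega$ of all points where the $c_i$ are distinct, and $AC(\TT;\Omega\times\RR^m)$ is open and dense in $AC(\TT;\RR^{2m})$. \qed

\begin{example}[An energy prescribed on a bounded set]
In step 2) above we may omit finitely many lattice points. Thus any $W\in\cW$ can be moved into $\cW_*$ by an arbitrarily small change that vanishes on a given bounded set of strains. The solutions need not remain in that set.
\end{example}

\begin{example}[A non-rich eigenframe]
Let
\[
W(v)=\sum_{j=1}^m\big(2j\,v_j^2+\cos v_j\big)+\eps\cos(v_1+\dots+v_m).
\]
For $\eps=0$ the eigenvalues are $c_j^2=4j-\cos v_j$, and they differ by at least $2$. At the point $(\pi/2,\dots,\pi/2)$, the vectors $2N_j$ form the standard basis and $|\kappa_1|=5$. For small $\eps$ the eigenvalues stay distinct everywhere, and this point stays non-degenerate. Since $D^2W$ is periodic, $W\in\cW_*$. The function $r_1\cdot\nabla c_1$ is analytic and not identically zero. So Theorem~\ref{thm-main} applies with $\Omega=\RR^m$.

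A frame is called rich if each pair of its vector fields is in involution \cite{bjk}. The eigenvector fields $(r_1,\mp c_1r_1)$ have the Lie bracket $(0,2\nabla_{r_1}(c_1r_1))$, which lies in their span only where $\nabla_{r_1}r_1=0$. For $m\geq2$, the second component of $r_1$ is
\[
\frac{\eps\cos(v_1+\dots+v_m)}{4+\cos v_1-\cos v_2}+O(\eps^2).
\]
For small $\eps\neq0$ it is not constant along the integral curves of $r_1$. The eigenframe is therefore not rich, and the system has no coordinates made of Riemann invariants. It nevertheless has global entropy solutions for an open and dense set of data in $AC(\TT;\RR^{2m})$.
\end{example}

\end{document}
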